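\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Rigidity and flexibility]{Rigidity and flexibility of quasiregularly elliptic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed $n$-manifold receiving a non-constant $K$-quasiregular map from $\R^n$. We prove that, if $\pi_1(N)$ has growth of order $n$, then there is a $K$-quasiregular homeomorphism from $\R^n$ onto the universal cover of $N$, and there is a quasiregular covering map $\bT^n\to N$. In particular, $N$ is aspherical. For lower orders of growth the situation is the opposite: if $n\ge4$, every such manifold that receives a map of non-zero degree from $\bT^n$ also receives a branched cover from $\bT^n$, and quasiregular ellipticity need not be assumed. This gives quasiregularly elliptic $n$-manifolds with $\pi_1=\Z^k$ and infinitely generated $\pi_2$ for all $n\ge5$ and $1\le k\le n-2$.
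\end{abstract}

\subjclass[2020]{30C65 (57M12)}

\maketitle

\section{Introduction}

This paper concerns the extent to which the fundamental group determines a closed quasiregularly elliptic manifold. Manifolds are connected and oriented, and $n\ge2$. A continuous map $f$ of class $W^{1,n}_{\mathrm{loc}}$ between Riemannian $n$-manifolds is \emph{$K$-quasiregular} if
\[
|Df|^n\le KJ_f\quad\text{almost everywhere},
\]
and $N$ is \emph{($K$-)quasiregularly elliptic} if there is a non-constant ($K$-)quasiregular map $\R^n\to N$. Non-constant quasiregular maps are open, discrete, sense-preserving, and almost everywhere differentiable; see \cite{Ri}. We write $\tilde N$ for the universal cover of $N$ and $\ord(G)$ for the order of polynomial growth of a group $G$. A \emph{covering map} is always unbranched.

Three general restrictions on a closed quasiregularly elliptic $n$-manifold $N$ are known. Varopoulos \cite{VSC} proved that $\ord(\pi_1(N))\le n$. Heikkil\"a and Pankka \cite[Theorem 1.1]{HP}, extending work of Prywes \cite{Pr}, proved that \emph{the graded algebra $H^*(N;\R)$ embeds into $\bigwedge^*\R^n$}. From these, Manin and Prywes \cite[Section 1.2]{MP} deduced that \emph{$\pi_1(N)$ is virtually abelian and its rank is not $n-1$}.

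The extremal case $\ord(\pi_1(N))=n$ was studied by Luisto and Pankka \cite{LP}, whose main theorem asserts the equivalence of conditions (1)--(3) below. However, as Pankka later observed, their argument for (1)$\Rightarrow$(2) shows only that $\tilde N$ is \emph{rationally} acyclic, and the implication is recorded as unproved in \cite[Section 1.2]{MP}. Our first theorem establishes it and identifies $\tilde N$ up to a quasiconformal map, with no loss in the distortion.

\begin{theorem}\label{thm:rigid}
For a closed $K$-quasiregularly elliptic $n$-manifold $N$, the following conditions are equivalent:
\begin{enumerate}
\item $\ord(\pi_1(N))=n$,
\item $N$ is aspherical,
\item $\pi_1(N)$ is torsion free and virtually $\Z^n$,
\item there is a quasiregular covering map $\bT^n\to N$, and
\item there is a $K$-quasiregular homeomorphism $\R^n\to\tilde N$.
\end{enumerate}
\end{theorem}

For $n\ne4$, condition (4) can also be derived from (2) and (3) by topological rigidity theorems, as in \cite[Corollary 1.2]{LP}. In dimension four that route gives only a topological covering map. The proof here is the same in all dimensions. The analogue of (3)$\Rightarrow$(2) for Lipschitz maps of positive asymptotic degree is due to Gromov \cite[2.45]{Gr}.

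Theorem \ref{thm:rigid} suggests a statement for all orders of growth, modelled on the Cheeger--Gromoll theorem \cite{CG} for non-negative Ricci curvature:
\begin{itemize}
\item[$(*)$] \emph{Every closed quasiregularly elliptic $n$-manifold with $\ord(\pi_1)=k$ has a finite cover which is a topological fiber bundle over $\bT^k$ with a closed simply connected fiber.}
\end{itemize}
We determine exactly when $(*)$ holds. The counterexamples come from our second theorem.

\begin{theorem}\label{thm:flex}
Let $N$ be a closed Riemannian $n$-manifold, $n\ge4$, with $\ord(\pi_1(N))<n$. If there is a continuous map $\bT^n\to N$ of non-zero degree, then there is a piecewise linear branched cover $\bT^n\to N$. In particular, $N$ is quasiregularly elliptic.
\end{theorem}

The next corollary answers a question of Manin and Prywes \cite[Section 1.7(1)]{MP}, who showed that these connected sums are elliptic in the sense of Gromov.

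\begin{corollary}\label{cor:sums}
Let $\Sigma$ be a smooth simply connected rational homology $n$-sphere, $n\ge4$. Then $\Sigma$ and $(\bT^k\times\bS^{n-k})\#\Sigma$, $1\le k\le n-2$, are quasiregularly elliptic.
\end{corollary}

In contrast, Theorem \ref{thm:rigid} shows that $\bT^n\#\Sigma$ is not quasiregularly elliptic if the homology of $\Sigma$ has torsion.

\begin{corollary}\label{cor:range}
Let $0\le k\le n$. Statement $(*)$ holds if and only if $n\le4$ or $k\in\{0,n-1,n\}$. In every other case there is a closed quasiregularly elliptic $n$-manifold with $\pi_1=\Z^k$ whose second homotopy group is not finitely generated.
\end{corollary}

These examples rely on torsion. We do not know whether $H_*(\tilde N;\Q)$ is finite dimensional for every closed quasiregularly elliptic $N$.

In dimension four, the homeomorphism types of closed quasiregularly elliptic manifolds were found, up to finite covers, in \cite{HP,MP}, using branched covers constructed by Piergallini and Zuddas \cite{PZ}. Exotic smooth structures were left open; see \cite[Section 1.3]{MP}, which also reports a result of Bais, Piergallini, and Zuddas for manifolds without $1$- and $3$-handles. Our two theorems give the following.

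\begin{corollary}\label{cor:four}
A closed Riemannian $4$-manifold is quasiregularly elliptic if and only if it has a finite cover which is either quasiconformally homeomorphic to $\bT^4$ or homeomorphic to one of
\[
\bT^2\times\bS^2,\quad \bS^1\times\bS^3,\quad \#^r(\bS^2\times\bS^2),\quad \#^s\C P^2\,\#^t\overline{\C P^2},\qquad 0\le r,s,t\le3 .
\]
\end{corollary}

The closest predecessor of Theorem \ref{thm:flex} is a theorem of Edmonds \cite{Ed}: \emph{a $\pi_1$-surjective map of degree at least three between closed $3$-manifolds is homotopic to a branched cover}.

\begin{remark}
For $N=\#^3(\bS^2\times\bS^2)$, Theorem \ref{thm:flex} agrees with \cite{PZ} and, like \cite{PZ}, contradicts \cite[Theorem 1.1]{PS}. The proof of \cite[Proposition 3.1]{PS} passes from an identity between cup products in $H^r(X)$ to the corresponding identity in $\bigwedge^rH^1(X)$. This step is not justified, since the cup product map need not be injective.
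\end{remark}

\subsection{Sketch of the proofs}

If $\ord(\pi_1(N))=n$, then $\tilde N$ looks like $\R^n$ from a distance. In Section \ref{sec:inj} we use the rescaling method of \cite{Pr,HP} to obtain a quasiregular limit map into $\R^n$. Near a point of differentiability with positive Jacobian, the limit has degree one. This forces the original map to be injective on domains whose images contain arbitrarily large balls of $\tilde N$. In Section \ref{sec:unif} we glue these charts by Sullivan's deformation theorem and finish the proof of Theorem \ref{thm:rigid}.

If $\ord(\pi_1(N))<n$, a map $\bT^n\to N$ can be repeated along a circle that it kills, which provides many sheets. In Section \ref{sec:add} we cancel the orientation-reversing part of the map against these sheets. The result is a branched cover, but its domain has acquired $1$-handles. In Section \ref{sec:remove} we remove the handles by surgery on the branch set. Section \ref{sec:lower} contains the proofs of Theorem \ref{thm:flex} and the corollaries.

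\section{Maximal growth and injectivity}\label{sec:inj}

In this section $N$ is a closed $K$-quasiregularly elliptic $n$-manifold with $\pi_1(N)\cong\Z^n$. We write $B(r)$ for the ball $B(0,r)\subset\R^n$.

Fix a smooth map $a\colon N\to\bT^n=\R^n/\Z^n$ inducing an isomorphism of fundamental groups. The classes $a^*[dx_1],\dots,a^*[dx_n]$ are linearly independent, so their product is non-zero by the Heikkil\"a--Pankka theorem. After composing $a$ with a reflection, we may thus assume that $\deg a>0$. A lift $A\colon\tilde N\to\R^n$ of $a$ is proper and Lipschitz, and $A(v\cdot y)=A(y)+v$ for deck transformations $v\in\Z^n$. Moreover,
\begin{equation}\label{eq:vol}
A^*(dx_1\wedge\dots\wedge dx_n)=c\,\vol_{\tilde N}+d\alpha,
\end{equation}
where $c>0$ and $\alpha$ is the lift of a smooth form on $N$.

\begin{theorem}\label{thm:charts}
There exist a linear map $\Lambda$ of $\R^n$ with $\det\Lambda>0$, integers $\ell_i\to\infty$, and $K$-quasiregular maps $g_i\colon B(i)\to\tilde N$ with the following properties, where $A_i=\ell_i^{-1}\Lambda^{-1}\circ A$.
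\begin{itemize}
\item[(a)] $A_i\circ g_i\to\id$ locally uniformly in $\R^n$.
\item[(b)] If $U\subset\R^n$ is bounded and open and $C\subset U$ is compact, then, for large $i$, the map $g_i|U$ is injective and $A_i^{-1}(C)\subset g_i(U)$.
\end{itemize}
\end{theorem}

Taking $U=B(1)$ and $C=\bar B(1/2)$, we see that every compact subset of $\tilde N$ lies in the open cell $g_i(B(1))$ for large $i$. Hence Theorem \ref{thm:charts} already implies that $N$ is aspherical.

We use two elementary properties of $A$. First, there is $C_0>0$ such that
\begin{itemize}
\item[(P)] any two points $y,y'\in\tilde N$ are joined by a path whose $A$-image stays within distance $C_0$ of the segment $[A(y),A(y')]$.
\end{itemize}
Indeed, join $y$ and $y'$ by paths of bounded length to a fixed $\Z^n$-orbit, take a lattice path close to the segment, and follow it by translates of $n$ fixed paths in $\tilde N$. Second, if $V\subset\tilde N$ is non-empty, bounded, and open, then each coordinate function $A^\nu$ of $A$ satisfies
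\begin{equation}\label{eq:max}
\osc_VA^\nu\le\osc_{\partial V}A^\nu+2C_0 .
\end{equation}
To see this, apply (P) to $y\in V$ and $y'=(\pm me_\nu)\cdot y$ with $m$ large. Both paths meet $\partial V$.

\begin{proof}[Proof of Theorem \ref{thm:charts}(a)]
Since $N$ is not a rational homology sphere, \cite[Proposition 2.1]{HP} provides $D>1$ and $K$-quasiregular maps $f_j\colon B(2)\to N$ with
\[
\lambda_j^n:=\int_{B(1)}J_{f_j}\to\infty\qquad\text{and}\qquad\int_{B(2)}J_{f_j}\le D\lambda_j^n .
\]
Lift these maps to $\tilde N$ so that the points $f_j(0)$ stay bounded, and put $u_j=\lambda_j^{-1}A\circ f_j$. Then $u_j(0)\to0$ and
\begin{equation}\label{eq:energy}
|Du_j|^n\le C_1\lambda_j^{-n}J_{f_j}
\end{equation}
with $C_1$ independent of $j$. In particular, $\int_{B(2)}|Du_j|^n\le C_1D$.

We claim that $(u_j)$ is equicontinuous. Let $\bar B(x,R)\subset B(2)$ and $0<r<t<R$. Since $f_j$ is open, $\partial f_j(B(x,t))\subset f_j(\partial B(x,t))$. By \eqref{eq:max},
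\[
\osc_{B(x,r)}u_j^\nu\le\osc_{\partial B(x,t)}u_j^\nu+2C_0/\lambda_j .
\]
For almost every $t$, the Sobolev inequality on spheres gives
\[
(\osc_{\partial B(x,t)}u_j^\nu)^n\le C(n)\,t\int_{\partial B(x,t)}|Du_j|^n .
\]
Integrating against $dt/t$ over $(r,R)$, we obtain
\[
\osc_{B(x,r)}u_j^\nu\le C(\log(R/r))^{-1/n}+2C_0/\lambda_j .
\]
As each $u_j$ is continuous and $\lambda_j\to\infty$, the claim follows. After passing to a subsequence, $u_j\to u$ locally uniformly and weakly in $W^{1,n}_{\mathrm{loc}}(B(2),\R^n)$.

Let $\psi\in C_c^\infty(B(2))$ be non-negative. By \eqref{eq:vol} and H\"older's inequality,
\[
\Big|\int\psi J_{u_j}-c\lambda_j^{-n}\int\psi J_{f_j}\Big|
=\lambda_j^{-n}\Big|\int d\psi\wedge f_j^*\alpha\Big|\le C\|d\psi\|_n\,\lambda_j^{-1}.
\]
The weak continuity of Jacobians, \eqref{eq:energy}, and the lower semicontinuity of the energy now yield
\[
\int\psi J_u=\lim_{j\to\infty}c\lambda_j^{-n}\int\psi J_{f_j}\ge\frac c{C_1}\int\psi|Du|^n .
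\]
Thus $u$ is quasiregular. If $\psi=1$ on $B(1)$, the limit is at least $c$, so $J_u>0$ on a set of positive measure. Choose a point $x_0$ at which $u$ is differentiable and $\Lambda=Du(x_0)$ has positive determinant.

Given $i$, choose $r>0$ so that $\bar B(x_0,ir)\subset B(2)$ and
\[
|r^{-1}(u(x_0+rx)-u(x_0))-\Lambda x|\le1/i\qquad\text{for }|x|\le i.
\]
Let $v_j\in\Z^n$ be a lattice point nearest to $-\lambda_ju(x_0)$. As $j\to\infty$,
\[
\lfloor r\lambda_j\rfloor^{-1}A(v_j\cdot f_j(x_0+rx))\to r^{-1}(u(x_0+rx)-u(x_0))
\]
uniformly for $|x|\le i$. Hence, for a sufficiently large $j$, the integer $\ell_i=\lfloor r\lambda_j\rfloor$ and the map $g_i(x)=v_j\cdot f_j(x_0+rx)$ satisfy $\ell_i\ge i$ and $|\ell_i^{-1}A\circ g_i-\Lambda|\le2/i$ on $B(i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charts}(b)]
Let $U\subset B(R)$ and put $B=B(R+4)$. Take $i>R+4$ so large that $|A_i\circ g_i-\id|<1$ on $\bar B$ and $C_0|\Lambda^{-1}|<\ell_i$. Then $g_i(\partial B)$ does not meet $A_i^{-1}(B(R+3))$. By (P), the set $E=A_i^{-1}(B(R+1))$ lies in one component of $\tilde N\setminus g_i(\partial B)$. The local degree $\deg(g_i,B,y)$ therefore has a constant value $m$ for $y\in E$.

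Let $\omega$ be a smooth $n$-form with integral one and compact support in $B(1)$. The map $A_i\circ g_i|B$ has degree one over $B(1)$, so
\[
1=\int_Bg_i^*A_i^*\omega=m\int_{\tilde N}A_i^*\omega=m\deg a .
\]
Hence $m=1$. The local degree is the sum of the local indices at the preimages, and these are positive integers. Thus each $y\in E$ has exactly one preimage $x\in B$. Since $g_i(U)\subset E$, the map $g_i|U$ is injective. If $A_i(y)\in C$, then $|x-A_i(y)|\le\sup_B|A_i\circ g_i-\id|$. For large $i$, independent of $y$, this gives $x\in U$.
\end{proof}

\section{Quasiconformal uniformization}\label{sec:unif}

In this section we prove Theorem \ref{thm:rigid}. We need Sullivan's quasiconformal version \cite{Su} of the Edwards--Kirby deformation theorem. It holds in every dimension; see Tukia--V\"ais\"al\"a \cite{TV} and Luukkainen \cite{Lu} for detailed proofs. We use the following form.

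\begin{theorem}[Sullivan]\label{thm:Sullivan}
Let $O\subset\R^n$ be open and let $Q,Q'\subset O$ be compact sets with $Q\subset\inter Q'$. Suppose that $t_i\colon O\to\R^n$ are locally quasiconformal embeddings converging locally uniformly to the inclusion. Then, for large $i$, there are locally quasiconformal embeddings $t_i'\colon O\to\R^n$, also converging locally uniformly to the inclusion, such that $t_i'=\id$ on $Q$ and $t_i'=t_i$ outside $Q'$.
\end{theorem}

\begin{lemma}\label{lem:torus}
Let $N$ be as in Section \ref{sec:inj}. Then there is a quasiregular covering map $\bT^n\to N$.
\end{lemma}

\begin{proof}
Let $N_i=\tilde N/\ell_i\Z^n$, and let $a_i\colon N_i\to\bT^n$ be induced by $\ell_i^{-1}A$. By an \emph{approximate section} over an open set $U\subset\bT^n$ we mean a sequence of maps $e_i\colon U\to N_i$, defined for large $i$, which are locally sense-preserving quasiconformal embeddings and satisfy $a_i\circ e_i\to\id$ locally uniformly. It suffices to find an approximate section over $\bT^n$. Indeed, its members are quasiregular covering maps by compactness, and $N_i$ covers $N$.

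Let $U'\subset\bT^n$ be a ball of radius $1/4$, identified with a ball in $\R^n$. Let $e_i'\colon U'\to N_i$ be the projection of $g_i\circ\Lambda^{-1}$. By Theorem \ref{thm:charts}, $(e_i')$ is an approximate section, $a_i\circ e_i'\to\id$ uniformly, and, for each compact $E\subset U'$,
\begin{equation}\label{eq:onto}
a_i^{-1}(E)\subset e_i'(U')\qquad\text{for large }i .
\end{equation}
Also $e_i'$ is injective for large $i$. Indeed, if $g_i(\Lambda^{-1}x)=(\ell_iv)\cdot g_i(\Lambda^{-1}x')$ with $v\in\Z^n$, then $|v|\le|x-x'|+o(1)<1$, so $v=0$ and $x=x'$.

The torus is a finite union of compact sets, each contained in such a ball. By induction, it is enough to prove the following: if $(e_i)$ is an approximate section over a neighborhood $U$ of a compact set $C$, and $C'\subset U'$ is compact, then there is an approximate section over a neighborhood of $C\cup C'$.

Choose open sets with $C\cap C'\subset O\Subset O_1\Subset U\cap U'$. By \eqref{eq:onto}, $t_i=(e_i')^{-1}\circ e_i$ is defined on $\bar O_1$ for large $i$, and it converges uniformly to the inclusion. Thus $\deg(t_i,O_1,y)=1$ for all $y\in t_i(O)$ when $i$ is large. As $t_i$ is a sense-preserving local homeomorphism, $t_i|O$ is an embedding.

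Apply Theorem \ref{thm:Sullivan} with a compact neighborhood $Q\subset O$ of $C\cap C'$, and replace $e_i$ on $O$ by $e_i'\circ t_i'$. The new sequence is an approximate section over $U$ which agrees with $(e_i')$ on $Q$. Choose open neighborhoods $W\subset U$ of $C$ and $W'\subset U'$ of $C'$ with $W\cap W'\subset Q$. The two sequences combine to an approximate section over $W\cup W'$.
\end{proof}

\begin{lemma}\label{lem:sameK}
Let $N$ be as in Section \ref{sec:inj}. Then there is a $K$-quasiregular homeomorphism $\R^n\to\tilde N$.
\end{lemma}

\begin{proof}
The covering map of Lemma \ref{lem:torus} lifts to a quasiconformal homeomorphism $\Phi\colon\R^n\to\tilde N$. The embeddings $(g_i|B(1))^{-1}\circ\Phi$ are uniformly quasiconformal, and their domains eventually contain any given ball. Choose sense-preserving similarities $S_i$ so that $h_i=S_i\circ(g_i|B(1))^{-1}\circ\Phi$ fixes $0$ and $(1,0,\dots,0)$. By the compactness theorems for quasiconformal maps \cite[Sections 19--21]{Va}, a subsequence converges locally uniformly to a quasiconformal homeomorphism $h$ of $\R^n$, and the inverses converge to $h^{-1}$. The homeomorphism $\Phi\circ h^{-1}$ is then a locally uniform limit of the $K$-quasiregular maps $g_i\circ S_i^{-1}$. It is $K$-quasiregular by \cite[Theorem VI.8.6]{Ri}, applied in $(1+\varepsilon)$-bilipschitz charts.
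\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By \cite[Theorem 1.3]{MP}, $N$ has a finite cover $\hat N$ with fundamental group $\Z^k$, where $k=\ord(\pi_1(N))$. This cover is again $K$-quasiregularly elliptic. If (1) holds, Lemmas \ref{lem:torus} and \ref{lem:sameK} applied to $\hat N$ give (4) and (5). Each of these implies (2). If (2) holds, then $\pi_1(N)$ has finite cohomological dimension and is therefore torsion free. Moreover, the closed $n$-manifold $\hat N$ is homotopy equivalent to $\bT^k$, so $k=n$. This gives (3), which implies (1).
\end{proof}

\section{Branched covers with extra handles}\label{sec:add}

In this section and the next we work in the piecewise linear category, with $n\ge4$. We use general position, collars, the disc theorem, Newman's theorem, and handle cancellation as presented in \cite{RS}.

A map is \emph{non-degenerate} if it embeds each simplex of some triangulation. For a non-degenerate map between $n$-manifolds, each $n$-simplex is \emph{positive} or \emph{negative}, according to whether its orientation is preserved. A \emph{branched cover} is a non-degenerate map with no negative simplices.

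Let $F\colon M\to N$ and $F'\colon M'\to N$ be maps between closed $n$-manifolds. We say that $F'$ is obtained from $F$ by \emph{adding a handle} if the two maps extend over an oriented cobordism from $M$ to $M'$ consisting of $M\times[0,1]$ and one $1$-handle. This relation depends only on the homotopy classes of the maps. It preserves the degree and $\pi_1$-surjectivity.

The basic example is the following. Suppose that $F$ maps two disjoint $n$-balls $\beta,\beta'\subset M$ homeomorphically onto the same ball, with opposite orientations. Remove their interiors and identify boundary points with the same image. We call this \emph{cancelling $\beta$ against $\beta'$}. The induced map is obtained from $F$ by adding a handle. To see this, attach $\beta\times[0,1]$ along $\beta$ and $\beta'$, map it by $(x,t)\mapsto F(x)$, and shrink the collar $\partial\beta\times[0,1]$ in the new boundary.

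\begin{theorem}\label{thm:add}
Let $N$ be a closed $n$-manifold, $P$ a closed $(n-1)$-manifold, and $f\colon P\times\bS^1\to N$ a map of positive degree whose restriction to $P$ is $\pi_1$-surjective. Then there is a $\pi_1$-surjective map $F\colon P\times\bS^1\to N$ of degree at least three from which a branched cover is obtained by adding finitely many handles.
\end{theorem}

The idea goes back to Alexander \cite{Al}, who replaced a negative simplex over $\bS^n$ by its complement. We take the complement inside a sheet that is already present. The next lemma ensures that there are enough sheets.

\begin{lemma}\label{lem:balls}
For every $q$ there are $n$-balls $D_1,\dots,D_q\subset N$ such that each point of $N$ lies in the interior of all but at most $n$ of them.
\end{lemma}

\begin{proof}
Triangulate $N$. By general position, choose successively images $Y_1,\dots,Y_q$ of the $(n-1)$-skeleton under homeomorphisms of $N$ so that the intersection of any $r$ of them has dimension at most $n-r$. Any $n+1$ of them have empty intersection, and the same holds for sufficiently small open neighborhoods $O_i\supset Y_i$. The compact set $N\setminus O_i$ lies in the interior of a finite union of disjoint balls, one in each component of $N\setminus Y_i$. Joining these balls by thin tubes along a tree gives $D_i$.
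\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:add}]
\emph{Step 1: one period.} We may assume that $f$ is non-degenerate. Regard it as a map on $P\times[0,1]$ with the same restriction $f_0$ to both ends. For a small ball $D$ about a generic point of $N$, the set $f^{-1}(D)$ is a disjoint union of balls in $P\times(0,1)$, each mapped homeomorphically onto $D$. The positive balls outnumber the negative ones by $\deg f$. Cancel each negative ball against a positive one. This gives a manifold $Z$, bounded by two copies of $P$, and a non-degenerate map $f'\colon Z\to N$.

Select one of the remaining positive balls and call it the \emph{sheet} of $Z$. Triangulate $Z$ so that $f'$ embeds each simplex, and let $m$ be the number of negative simplices. Their images do not meet $\inter D$.

\emph{Step 2: repetition.} Put
\[
q=n+n(n+1)m+1,
\]
and let $D_1,\dots,D_q$ be as in Lemma \ref{lem:balls}. By the disc theorem, there are homeomorphisms $\phi_i$ of $N$, isotopic to the identity, with $\phi_i(D)=D_i$. Choose non-degenerate homotopies $h_i\colon P\times[0,1]\to N$ from $\phi_i\circ f_0$ to $\phi_{i+1}\circ f_0$, with indices modulo $q$. Triangulate their domains, and let $m'$ be their total number of negative simplices.

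Let $L=(n+1)L'$, where $L'\ge m'$ is a positive integer. Define $F\colon P\times\bS^1\to N$ by concatenating $L$ copies of $\phi_1\circ f$, then $h_1$, then $L$ copies of $\phi_2\circ f$, and so on, ending with $h_q$. This map is $\pi_1$-surjective. Counting preimages shows that $\deg F-qL\deg f$ does not depend on $L$. We fix $L'$ so large that $\deg F\ge3$.

Perform the cancellations of Step 1 in every copy of $f$, and call the resulting map $F_1\colon M_1\to N$. For each $i$, the manifold $M_1$ contains a \emph{block} of $L$ copies of $Z$. The $i$th block has $L$ disjoint sheets, each mapped homeomorphically onto $D_i$. It has $mL$ negative simplices, whose images miss $\inter D_i$. Outside the blocks there are $m'$ negative simplices. (The triangulations need not match along the copies of $P$.) In each block, color the sheets with the colors $0,\dots,n$, using each color $L'$ times.

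\emph{Step 3: matching negative pieces with sheets.} Take a triangulation $\mathcal T$ of $N$ in which the image of every negative simplex is a subcomplex. For $s\in\mathcal T$, let $H_s$ be the closed star of the barycenter $\hat s$ in the second barycentric subdivision $\mathcal T''$. Distinct simplices of the same dimension have disjoint sets $H_s$. If $\mathcal T$ is fine enough, then by Lemma \ref{lem:balls} and the Lebesgue number lemma each $s$ has a set $J_s$ of $q-n$ indices such that $H_s\subset\inter D_i$ for all $i\in J_s$.

Let $\sigma$ be a negative simplex. For $s\subset F_1(\sigma)$, the star of $\hat s$ in $\mathcal T''|F_1(\sigma)$ is an $n$-ball contained in $H_s$. Call its preimage in $\sigma$ a \emph{piece of type $s$}. The pieces have disjoint interiors and cover the negative simplices.

A block with index in $J_s$ contains no piece of type $s$. Hence there are at most $nmL+m'$ pieces of type $s$. On the other hand, the number of sheets of color $\dim s$ in the blocks with index in $J_s$ is
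\[
(q-n)L'=nmL+L'\ge nmL+m' .
\]
We may therefore assign distinct such sheets to the pieces of type $s$. Do this for every $s$. For a piece $\beta$, let $\beta'$ be the ball with $F_1(\beta')=F_1(\beta)$ in the interior of the assigned sheet. Two pieces assigned to the same sheet have distinct types of equal dimension. Thus the balls $\beta'$ are pairwise disjoint. They are also disjoint from all pieces.

\emph{Step 4: cancellation.} Enlarge each $\beta'$ by a thin outer collar to a ball $\beta^+$ in the interior of its sheet, keeping these balls disjoint. Remove an inner collar from $\beta$ to obtain a ball $\beta^-\subset\inter\beta$. The homeomorphism $\iota=(F_1|\beta')^{-1}\circ F_1\colon\beta\to\beta'$ reverses orientation. Hence $\iota|\partial\beta$ extends, as a product, to an orientation-\emph{preserving} homeomorphism
\[
j\colon\beta\setminus\inter\beta^-\to\beta^+\setminus\inter\beta' .
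\]
Extend $j|\partial\beta^-$ by coning to a homeomorphism $\beta^-\to\beta^+$, which reverses orientation. The resulting map $j\colon\beta\to\beta^+$ is homotopic to $\iota$ relative to $\partial\beta$.

Replace $F_1$ by $F_1\circ j$ on each piece. The new map is homotopic to $F_1$ and non-degenerate, and it reverses orientation only on the balls $\beta^-$. All the balls $\beta^\pm$ are pairwise disjoint. Cancelling each $\beta^-$ against $\beta^+$ therefore produces a branched cover.
\end{proof}

\section{Removal of the handles}\label{sec:remove}

In this section we show that the handles added in Theorem \ref{thm:add} are not needed.

\begin{theorem}\label{thm:remove}
Let $F\colon M\to N$ be a $\pi_1$-surjective map of degree at least three between closed $n$-manifolds, $n\ge4$. If a branched cover is obtained from $F$ by adding finitely many handles, then $F$ is homotopic to a branched cover.
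\end{theorem}

The local model is a higher dimensional form of the Montesinos trick \cite{Mo}. Let $I=[-1,1]$, let $\rho$ be the involution of $I^{n+1}$ that changes the signs of the second and third coordinates, and let $\pi\colon I^{n+1}\to I^{n+1}/\rho$ be the quotient map. Write
\[
\partial I^{n+1}=X_1\cup X_2,\qquad X_1=\partial I^2\times I^{n-1},\quad X_2=I^2\times\partial I^{n-1}.
\]
The quotient of a square by a half-turn is a disc. Hence $I^{n+1}/\rho$ is a ball and $\partial I^{n+1}/\rho$ is an $n$-sphere. The map $\pi|X_1$ is the product of $\id_{I^{n-2}}$ with the double cover of a disc by the annulus $\partial I^2\times I$, branched at two points. In particular, $X_1/\rho$ is an $n$-ball. By Newman's theorem, so is $X_2/\rho$.

The next lemma finds this model around any loop that is killed in $N$. Its second step is a form of the Hurwitz moves used in low dimensions in \cite{BE,Ed}.

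\begin{lemma}\label{lem:loop}
Let $G\colon M'\to N$ be a $\pi_1$-surjective branched cover of degree at least three between closed $n$-manifolds. Let $\gamma$ be a loop in $M'$ whose image is contractible in $N$. Then there are a branched cover $G'$ homotopic to $G$ and embeddings $e\colon X_1\to M'$ and $\bar e\colon X_1/\rho\to N$ such that $G'\circ e=\bar e\circ\pi$ and the circle $e(\partial I^2\times\{0\})$ is freely homotopic to $\gamma$.
\end{lemma}

\begin{proof}
Let $w_m\colon D^2\to D^2$ be the cone on the $m$-fold covering of $\partial D^2$. A value of a branched cover is \emph{regular} if it has an evenly covered neighborhood. It is \emph{simple} if it is the center of a \emph{standard neighborhood} $D^2\times D^{n-2}$, over which the map consists of one copy of $w_2\times\id$ and of homeomorphisms.

\emph{Step 1: simple values.} Make $G$ simplicial and let $Y$ be the $(n-2)$-skeleton of $N$. Then $G$ is a covering map over $N\setminus Y$. About an interior point of each $(n-2)$-simplex $s$, choose a small ball $U_s=D^2\times D^{n-2}$ meeting $Y$ in $\{0\}\times D^{n-2}$. We take these balls disjoint and such that $G$ has the form $w_m\times\id$ on each component of $G^{-1}(U_s)$.

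We modify $G$ on each such component. Let $w'\colon D^2\to D^2$ be a branched cover which equals $w_m$ on $\partial D^2$ and has $m-1$ branch points of index two. For each $s$, arrange that the branch points of all these maps $w'$ have distinct images. Consider the self-map of $\partial(D^2\times[0,1])$ given by $w'$ on the bottom, $w_m$ on the top, and $w_m\times\id$ on the side. Coning extends it to a branched cover $\Gamma$ of $D^2\times[0,1]$. Write $D^{n-2}$ as the union of a smaller ball $D_0$ and a collar $[0,1]\times\bS^{n-3}$. Replace $w_m\times\id$ by $w'\times\id$ over $D_0$ and by $\Gamma\times\id$ over the collar. The boundary values do not change.

We obtain a branched cover $G'$ homotopic to $G$. It agrees with $G$ over
\[
N^\circ=N\setminus\Big(Y\cup\bigcup_s\inter U_s\Big),
\]
which is a deformation retract of $N\setminus Y$ and consists of regular values of $G'$. Each disc $D^2\times\{0\}\subset U_s$ consists of regular values and finitely many simple values of $G'$.

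\emph{Step 2: vanishing paths.} Fix $p\in N^\circ$ and let $\Omega=(G')^{-1}(p)$. This set has at least three points. We compose paths from left to right. Call a path $c$ from $p$ to a simple value \emph{admissible} if all its other points are regular values and it ends with a radial segment of $D^2\times\{0\}$ in a standard neighborhood. Let $c_x$ denote its lift starting at $x\in\Omega$. Exactly two of the lifts, say $c_x$ and $c_y$, have a common endpoint. We call the homotopy class of $c_xc_y^{-1}$, relative to its endpoints, a \emph{vanishing class}. For $x\ne y$, let $V(x,y)$ be the set of vanishing classes from $x$ to $y$. Inverses of vanishing classes are vanishing classes.

Let $\mu_c$ be the loop that follows $c$ almost to its end, encircles the branch values once in the standard neighborhood, and returns. Its lifts from $x$ and $y$ represent $c_xc_y^{-1}$ and $c_yc_x^{-1}$. Its other lifts are contractible loops in $M'$.

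Call a path between points of $\Omega$ \emph{null} if its $G'$-image is contractible in $N$. Vanishing classes are null, and by $\pi_1$-surjectivity any two points of $\Omega$ are joined by a null path. We claim that
\begin{equation}\label{eq:claim}
\text{every null path from $x$ to $y\ne x$ represents a class in $V(x,y)$.}
\end{equation}
This follows from three observations.

(i) \emph{Every null path is homotopic to a product of vanishing classes.} By general position and the deformation retraction, we may assume that the path lies over $N^\circ$. The kernel of $\pi_1(N^\circ)\to\pi_1(N)$ is normally generated by the loops $\partial D^2\times\{0\}\subset U_s$. By Step 1, the image of the path is therefore homotopic, through regular values, to a product of loops $\mu_c^{\pm1}$. Now lift this homotopy.

(ii) \emph{If $a\in V(x,y)$, $b\in V(y,z)$, and $x\ne z$, then $ab\in V(x,z)$.} Let $c$ and $c'$ be admissible paths defining $a$ and $b$. The path $\mu_{c'}c$ is admissible. Its lifts from $x$ and $z$ are homotopic to $c_x$ and $b^{-1}c_y$, so its vanishing class is $c_xc_y^{-1}b=ab$.

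(iii) \emph{If $a_1,a_2,a_3\in V(x,y)$, then $a_1a_2^{-1}a_3\in V(x,y)$.} Since $\Omega$ has at least three points, (i) gives a vanishing class from $x$ or $y$ to a third point $z$. By (ii), in either case there is $b\in V(y,z)$. Repeated use of (ii) gives $a_1b\in V(x,z)$, then $b^{-1}a_2^{-1}\in V(z,x)$, then $b^{-1}a_2^{-1}a_3\in V(z,y)$, and finally $(a_1b)(b^{-1}a_2^{-1}a_3)\in V(x,y)$.

To prove \eqref{eq:claim}, write the class of the path as a shortest product of vanishing classes. By (ii), the successive endpoints alternate between $x$ and $y$, so the number of factors is odd. By (iii), it is one.

\emph{Step 3: the model.} Base $\gamma$ at $x\in\Omega$, and choose $y\ne x$ in $\Omega$. By \eqref{eq:claim}, there is a class $a'\in V(x,y)$, and $a=\gamma a'$ also lies in $V(x,y)$. Let $c$ and $c'$ be admissible paths defining $a$ and $a'$. Slide the endpoint of $c'$ slightly along the branch values, if necessary, so that the two endpoints differ. By general position, we may then assume that $c^{-1}c'$ is an embedded arc. Its lifts through $x$ and $y$ form a circle representing $a(a')^{-1}=\gamma$.

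Let $U$ be the union of two small standard neighborhoods of the ends of the arc and a thin tube of regular values along the rest. Together with its branch values, $U$ is homeomorphic to $(D^2,\{\text{two points}\})\times I^{n-2}$. The component of $(G')^{-1}(U)$ containing our circle is the double cover of $U$ branched along both $(n-2)$-discs, and the circle generates its fundamental group. This double cover is equivalent to $\pi|X_1$, which gives $e$ and $\bar e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:remove}]
By induction, removing the last handle first, we may assume that a single handle is added. Let $W$ be the corresponding cobordism and $G\colon M'\to N$ the branched cover. Since $F$ is $\pi_1$-surjective, an arc running along the handle can be closed up outside the handle to a circle $\gamma\subset M'$ with contractible image in $N$. This circle meets the belt sphere of the handle transversally in one point.

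Apply Lemma \ref{lem:loop}. The maps $F$ and $G'$ extend over $W$. Attach $I^{n+1}$ to $W$ as a $2$-handle along $e$. The new upper boundary is
\[
M''=(M'\setminus\inter e(X_1))\cup X_2 .
\]
The balls $X_1/\rho$ and $X_2/\rho$ have the same boundary. By coning, the restriction of $\bar e$ to this boundary extends to a homeomorphism $\kappa$ from $X_2/\rho$ onto the ball $U=\bar e(X_1/\rho)$. Define $G''\colon M''\to N$ to be $\kappa\circ\pi$ on $X_2$ and $G'$ elsewhere. Since $\rho$ preserves orientation, all simplices of $X_2$ have the same sign. This sign is positive, because the boundary map $\partial X_2\to\partial U$ has the same degree as $G'\colon\partial e(X_1)\to\partial U$. Hence $G''$ is a branched cover. As $U$ is contractible, the map to $N$ extends over the $2$-handle.

Since $n\ge4$, homotopic embedded circles in $M'$ are ambient isotopic. The attaching circle of the $2$-handle is thus isotopic to $\gamma$, and the two handles cancel, whatever the framing. The whole cobordism is therefore homeomorphic to $M\times[0,1]$ relative to $M\times\{0\}$. It provides a homotopy from $F$ to a branched cover.
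\end{proof}

\section{Quasiregularly elliptic manifolds of lower growth}\label{sec:lower}

In this section we prove the remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Give $N$ a smooth triangulation, and let $f\colon\bT^n\to N$ have non-zero degree. Then $f_*\Z^n$ has finite index in $\pi_1(N)$. It contains a subgroup $H\cong\Z^k$ of finite index, where $k=\ord(\pi_1(N))<n$. Let $\hat N$ be the finite cover corresponding to $H$. The map $f$ lifts to a $\pi_1$-surjective map $\R^n/f_*^{-1}(H)\to\hat N$ of non-zero degree.

The kernel of $f_*^{-1}(H)\to H$ is a non-trivial direct summand. Choose a basis of the lattice $f_*^{-1}(H)$ whose last vector lies in this kernel. After changing the sign of that vector if necessary, we obtain a map $\bT^{n-1}\times\bS^1\to\hat N$ of positive degree which is $\pi_1$-surjective on $\bT^{n-1}$. Theorems \ref{thm:add} and \ref{thm:remove} give a branched cover $\bT^n\to\hat N$, and hence a branched cover $\bT^n\to N$.

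This map is affine and orientation-preserving on each of finitely many simplices, and smooth triangulations are bilipschitz. So it is quasiregular; see also \cite[Appendix B]{HP}. Composing it with $\R^n\to\bT^n$ shows that $N$ is quasiregularly elliptic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sums}]
Let $0\le k\le n-2$ and $X=\bT^k\times\bS^{n-k}$; the case $k=0$ will give $\Sigma$ itself. There is a map $\bT^n\to X$ of degree one. By Theorem \ref{thm:flex}, it suffices to find a map $X\to X\#\Sigma$ of non-zero degree; compare \cite[Theorem 1.6]{MP}.

Let $\Sigma_0$ be $\Sigma$ with an open ball removed. It is simply connected and rationally acyclic, so its homotopy groups are finite by Serre's theorem. Let $d$ be the order of $[\partial\Sigma_0]$ in $\pi_{n-1}(\Sigma_0)$. Let $\phi\colon X\to X$ be the product of the identity of $\bT^k$ and the winding map $(re^{i\theta},y)\mapsto(re^{id\theta},y)$ of $\bS^{n-k}\subset\C\times\R^{n-k-1}$. Let $D\subset X$ be the product of a closed ball in $\bT^k$ and the hemisphere $\{y_1\ge0\}$.

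The map $\phi$ preserves $X_0=X\setminus\inter D$ and restricts to a self-map of $\partial D$ of degree $d$. In $X\#\Sigma=X_0\cup\Sigma_0$, the map $\phi|\partial D$ therefore extends to a map $D\to\Sigma_0$. Together with $\phi|X_0$, this defines a map $X\to X\#\Sigma$ of degree $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
Statement $(*)$ is trivial for $k=0$ and vacuous for $k=n-1$. For $k=n$ it follows from Theorem \ref{thm:rigid}. In the remaining cases with $n\le4$, a finite cover of the manifold is homeomorphic to $\bT^k\times\bS^{n-k}$ by the classification in dimensions three and four; see \cite{Jo} and \cite[Section 1.3]{MP}.

Let $n\ge5$ and $1\le k\le n-2$. The Wu manifold $SU(3)/SO(3)$ is a simply connected rational homology $5$-sphere with $H_2=\Z/2$. Remove an open ball from it to obtain $V$, and let $\Sigma$ be the boundary of $V\times I^{n-4}$, with corners smoothed. As the boundary of a rationally acyclic manifold, $\Sigma$ is a rational homology $n$-sphere. As the double of $V\times I^{n-5}$, it is simply connected and retracts onto $V$. Hence $H_2(\Sigma;\Z)\ne0$.

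By Corollary \ref{cor:sums}, $N=(\bT^k\times\bS^{n-k})\#\Sigma$ is quasiregularly elliptic. Its universal cover is the connected sum of $\R^k\times\bS^{n-k}$ with one copy of $\Sigma$ for each element of $\Z^k$. Thus $\pi_2(N)\cong H_2(\tilde N;\Z)$ contains $\bigoplus_{\Z^k}H_2(\Sigma;\Z)$ and is not finitely generated. For a bundle as in $(*)$, the group $\pi_2$ is the second homology group of the fiber, which is finitely generated. So $(*)$ fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
The condition is necessary by the topological classification \cite[Section 1.3]{MP} and Theorem \ref{thm:rigid}. Conversely, the case of $\bT^4$ is clear. Each of the other listed manifolds has $\ord(\pi_1)\le2$ and receives a map of non-zero degree from $\bT^4$; for the simply connected ones see \cite{PZ}. Both properties are invariant under homeomorphisms and pass from a finite cover to the base, so Theorem \ref{thm:flex} applies.
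\end{proof}

\end{document}
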